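\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{repmain}{Theorem \ref{Thm:Main}}
\newtheorem*{repmany}{Theorem \ref{Thm:Many}}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{que}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Sa}{\mathrm{Sa}}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{A uniquely ergodic Polish group with\\ non-metrizable universal minimal flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Polish group is \emph{uniquely ergodic} if each of its minimal flows carries exactly one invariant probability measure. We settle the problem of whether such a group must have a metrizable universal minimal flow, by constructing a closed subgroup of $S_\infty$ for which this fails. In the other direction, we prove that the universal minimal flow of a uniquely ergodic Polish group always has a comeager orbit. Both results use Zucker's topometric structure on maximally highly proximal flows. The example also needs a new Ramsey theorem, for finite posets equipped with a probability measure on their linear extensions.
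\end{abstract}

\section{Introduction}

Fix a Polish group $G$. By a \emph{$G$-flow} we mean a continuous right action of $G$ on a non-empty compact Hausdorff space. A flow is \emph{minimal} when all of its orbits are dense, and every minimal flow is a factor of the \emph{universal minimal flow} $M(G)$. The group is \emph{amenable} if $M(G)$ carries an invariant probability measure. Following Angel, Kechris, and Lyons \cite{AKL}, it is \emph{uniquely ergodic} if every minimal flow carries exactly one, or equivalently if $M(G)$ does. Compact groups are uniquely ergodic, as are the \emph{extremely amenable} groups, for which $M(G)$ is a point. So are $S_\infty$, the automorphism group of the random graph, and many other automorphism groups \cite{AKL,JT}.

The property does not occur in classical dynamics. The following is due to Weiss \cite{W} for countable groups and to Jahel and Zucker \cite{JZ2} in general.

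\begin{fact}\label{Fact:LC}
A locally compact, non-compact Polish group is never uniquely ergodic.
\end{fact}

These groups have non-metrizable universal minimal flows. Jahel and Zucker \cite{JZ1} point out that $M(G)$ is metrizable for all known uniquely ergodic Polish groups. We consider the problem of whether this is always so: \emph{does unique ergodicity imply that $M(G)$ is metrizable?} This is the converse of the question in \cite{AKL} of whether amenability and metrizability of $M(G)$ imply unique ergodicity. To our knowledge, Fact~\ref{Fact:LC} has been the only general result towards it.

Our approach comes from Zucker's work \cite{Z} on \emph{maximally highly proximal} (MHP) flows, a class which includes $M(G)$. Extending a construction of Ben Yaacov, Melleray, and Tsankov \cite{BYMT}, he equips each MHP flow with a canonical metric $\partial$ refining its topology. A minimal MHP flow is metrizable when the metric and the topology agree at every point, and has a comeager orbit when they agree at some point. We study how $\partial$ interacts with an invariant measure. If the two agree nowhere, then most small $\partial$-balls are null, and this lets us build many invariant measures.

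\begin{repmany}
Let $G$ be an amenable Polish group and $X$ a minimal MHP flow with no comeager orbit. Then $X$ carries at least $2^{\mathfrak c}$ ergodic invariant measures.
\end{repmany}

Hence $M(G)$ has a comeager orbit whenever $G$ is uniquely ergodic, which generalizes Fact~\ref{Fact:LC}. On the other hand, unique ergodicity turns out to be compatible with the metric and the topology agreeing only \emph{almost} everywhere. This gives our main theorem.

\begin{repmain}
There is a closed subgroup $G$ of $S_\infty$ which is uniquely ergodic and for which $M(G)$ is not metrizable.
\end{repmain}

The first groups for which $M(G)$ is non-metrizable and has a comeager orbit were found by Kwiatkowska \cite{Kw}; see \cite{BT,BZ} for further examples and for the general theory. Her groups act on dendrites and are not amenable. Ours acts on the space $X$ of linear extensions of a countable poset. The full automorphism group of the generic poset preserves no measure on this space \cite{KS}, so we make a generic measure $\mu$ part of the structure. A probabilistic form of Arrow's theorem, in the spirit of \cite{BS,McL}, shows that $\mu$ is the only invariant measure. The group also preserves the germs of certain infinite increasing chains. The position of a point relative to such a chain takes infinitely many values, and this is what destroys metrizability. Finally, a Ramsey theorem (Theorem~\ref{Thm:Ramsey}) identifies $M(G)$ with the universal highly proximal extension of $X$, which is one-to-one over a set of full measure.

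\subsection*{Notation}

Measures are regular Borel probability measures unless we call them signed. If $\rho$ is a measure on a flow, then $\rho g$ is its image under $g$. An invariant measure is \emph{ergodic} if it is an extreme point of the set of invariant measures. A measure on a finite set is \emph{positive} if every point has positive mass, and \emph{rational} if all masses are rational.

For a poset $(P,<)$, we write $\LE(P)$ for the set of its linear extensions. If $\sigma\in\LE(P)$, then $x\prec_\sigma y$, or just $x\prec y$, means that $x$ precedes $y$ in $\sigma$. Subsets carry the induced order. We use freely that the restriction map $\LE(P)\to\LE(S)$ is onto for each $S\subseteq P$. The image of a measure under this map is its \emph{marginal} on $S$.

\section{MHP flows}

We recall what we need from \cite{Z}. Fix a compatible left-invariant metric of diameter at most $1$ on $G$, and let $U_c$ be the open ball of radius $c$ about the identity. A flow $X$ is \emph{MHP} if $\overline A\subseteq\mathrm{int}(\overline{AU_c})$ for all open $A\subseteq X$ and all $c>0$. A factor map $\pi\colon Y\to X$ is \emph{highly proximal} if for each non-empty open $A\subseteq Y$, the open set $\pi_{fib}(A)=\{x:\pi^{-1}(x)\subseteq A\}$ is non-empty. In that case, preimages of dense sets are dense, and each point above a point with dense orbit has dense orbit.

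\begin{fact}[\cite{Z}, Section 3]\label{Fact:SG}
The flow $M(G)$ is MHP. Each flow $X$ has a highly proximal extension $\pi_X\colon S_G(X)\to X$ with $S_G(X)$ MHP. For a closed subgroup $H$, the Samuel compactification $\Sa(H\backslash G)$ admits a $G$-map to every flow with an $H$-fixed point.
\end{fact}

On an MHP flow $X$, one defines $\partial$ by
\begin{equation}\label{Eq:Topometric}
\partial(x,y)\le c\iff y\in\overline{AU_{c+\epsilon}}\ \text{ for every open $A\ni x$ and every $\epsilon>0$.}
\end{equation}
Write $x[c]=\{y:\partial(x,y)\le c\}$. We call $x$ a \emph{compatibility point} if $x[c]$ is a neighborhood of $x$ for every $c>0$.

\begin{fact}[\cite{Z}]\label{Fact:Z}
Let $X$ be an MHP flow.
\begin{enumerate}
\item $\partial$ is a metric, the balls $x[c]$ are closed in $X$, and each $g\in G$ is $\partial$-uniformly continuous (Propositions 4.4 and 4.5).
\item $X$ is metrizable iff $\partial$ induces its topology (Theorem 5.3).
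\item If some compatibility point has dense orbit, then $X$ has a comeager orbit. If $H$ is the stabilizer of a point in a comeager orbit, then $X\cong\Sa(H\backslash G)$ (Theorem 5.5 and its proof).
\item If $\Sa(H\backslash G)$ is minimal and $H$ is extremely amenable, then $\Sa(H\backslash G)\cong M(G)$ (Theorem 7.5).
\item If $X$ is minimal and has no comeager orbit, then for some $c>0$ and some non-empty open $A$, the ball $x[c]$ is nowhere dense for all $x\in A$ (Lemma 8.2).
\end{enumerate}
\end{fact}

\section{Invariant measures on MHP flows}

In this section $X$ is a minimal MHP flow with no comeager orbit. The results here are not used in the construction of the example.

\begin{lemma}\label{Lem:Null}
There is $c>0$ such that for each measure $\mu$ on $X$, comeagerly many $x\in X$ satisfy $\inf\{\mu(\overline{AU_{2c}}):A\ni x\text{ open}\}=0$.
\end{lemma}

\begin{proof}
Finitely many translates of the open set in Fact~\ref{Fact:Z}(5) cover $X$. By Fact~\ref{Fact:Z}(1), there is then $c>0$ such that every ball $x[4c]$ is nowhere dense. Let $T=\{x:\mu(x[2c])>0\}$, and let $T_0\subseteq T$ be maximal with all distances greater than $4c$. The balls $x[2c]$ for $x\in T_0$ are disjoint, so $T_0$ is countable. Hence $T\subseteq\bigcup_{x\in T_0}x[4c]$ is meager. For $x\notin T$, the closed sets $\overline{AU_{2c}}$ with $A\ni x$ open form a directed family whose intersection lies in the null set $x[2c]$, by \eqref{Eq:Topometric}. Regularity of $\mu$ finishes the proof.
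\end{proof}

The use of ultrafilters in the next proof follows Chou's method for counting invariant means \cite{Chou}.

\begin{theorem}\label{Thm:Many}
Let $G$ be an amenable Polish group and $X$ a minimal MHP flow with no comeager orbit. Then $X$ carries at least $2^{\mathfrak c}$ ergodic invariant measures.
\end{theorem}

\begin{proof}
Fix an invariant measure $\mu$, a dense sequence $(g_i)$ in $G$, and $c$ as in Lemma~\ref{Lem:Null}. Let $D$ be the dense set of $x$ such that every $xg_i$ satisfies the conclusion of that lemma. We choose open sets $A_k$ and measures $\rho_k$ such that, with $K_k=\overline{A_kU_{2c}}$,
$$\mu(K_k)<2^{-k-3},\qquad A_k\cap K_j=\emptyset\ \ (j<k),\qquad(\rho_kg_i)(A_k)>3/4\ \ (i\le k).$$
At step $k$, put $K=\bigcup_{j<k}K_j$. The measures $\rho$ with $(\rho g_i)(K)<1/4$ for all $i\le k$ form a weak*-open set containing $\mu$. So this set contains some $\rho_k$ supported on a finite set $F\subseteq D$. Let $A_k$ be a union of sufficiently small neighborhoods of the points of $\bigcup_{i\le k}Fg_i\setminus K$.

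The sets $A_kU_c$ are pairwise disjoint. Put $A_S=\bigcup_{k\in S}A_k$ for $S\subseteq\N$. As $X$ is MHP, $\overline{A_S}\subseteq\mathrm{int}(\overline{A_SU_c})$, so disjoint sets $S$ give disjoint sets $\overline{A_S}$. Thus the closed sets $Z_{\mathcal U}=\bigcap_{S\in\mathcal U}\overline{A_S}$, for $\mathcal U$ a non-principal ultrafilter on $\N$, are pairwise disjoint.

Let $\rho=\lim_{\mathcal U}\rho_k$. The mass of a closed set is upper semi-continuous in the measure. So for $S\in\mathcal U$ we have $(\rho g)(\overline{A_S})\ge3/4$, first for $g=g_i$ and then for all $g\in G$. By regularity, $(\rho g)(Z_{\mathcal U})\ge3/4$ for all $g$. The measures with this last property form a compact, convex, invariant set, which by amenability contains an invariant measure. By Bauer's maximum principle, some ergodic measure gives $Z_{\mathcal U}$ mass at least $3/4$. Different ultrafilters yield different measures.
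\end{proof}

\begin{cor}\label{Cor:GPP}
If $G$ is a uniquely ergodic Polish group, then $M(G)$ has a comeager orbit.
\end{cor}

\section{Weighted posets}

We now introduce the finite structures from which the example is built.

\begin{defin}
A \emph{weighted poset} is a finite poset $A$ together with a subset of \emph{marked} points and a positive rational measure $\mu_A$ on $\LE(A)$. Each subset of $A$ is a weighted poset when given the marginal of $\mu_A$. An \emph{embedding} is an isomorphism onto such a substructure.
\end{defin}

Suppose $B_1$ and $B_2$ are weighted posets meeting in a common substructure $A$, possibly empty. Order $B_1\cup B_2$ by the transitive closure of the two orders; this induces the given order on each $B_i$. Linear extensions of $B_1$ and $B_2$ which agree on $A$ have a common extension, and all linear extensions of $B_1\cup B_2$ arise in this way. Sample an order from $\mu_A$, extend it to $B_1$ and $B_2$ independently using the conditional laws, and choose a common extension uniformly. This makes $B_1\cup B_2$ a weighted poset with substructures $B_1$ and $B_2$, the \emph{free amalgam} over $A$.

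We will twice use the following operation. Let $\sigma\in\LE(P)$, and let $D_1,\dots,D_k$ be down-sets of $P$. To \emph{sort $\sigma$ by $D_1,\dots,D_k$}, put $x$ before $y$ if the first $D_i$ which separates them contains $x$, and follow $\sigma$ on pairs that no $D_i$ separates. The result is a linear extension, and sorting commutes with restriction to subsets. If the $D_i$ are initial segments of $\tau\in\LE(P)$, and $\sigma$ agrees with $\tau$ on the unseparated pairs, then the result is $\tau$.

Given a weighted poset $C$, let $C^+$ be the poset obtained by replacing each marked point $x$ with a chain $x'<x$. The new point $x'$ is unmarked, and it compares with all other points as $x$ does.

\begin{prop}\label{Prop:Split}
To each weighted poset $C$ and rational $\epsilon>0$ one can assign, invariantly under isomorphisms, a rational signed measure $\mu_C^\epsilon$ on $\LE(C^+)$ such that:
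\begin{enumerate}
\item its marginal on $C$ is $\mu_C$, and its marginal on $A^+$ is $\mu_A^\epsilon$ for each $A\subseteq C$;
\item for fixed $C$ and all small $\epsilon$, it is a positive measure;
\item as $\epsilon\to0$, the probability that each $x'$ immediately precedes $x$ tends to $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L$ be the set of marked points. For $S\subseteq L$, put $S'=\{x':x\in S\}$ and $C_S=C\cup S'$. We first define a measure $\rho_S$ on $\LE(C_S)$, with $\rho_\emptyset=\mu_C$. Regard each $\sigma\in\LE(C)$ as an order on $C_S$ by placing $x'$ immediately before $x$. For $S\neq\emptyset$, independently choose $\sigma$ according to $\mu_C$, a uniform $s\in S$, and a uniform subset $R\subseteq S\cup S'$, and form the down-set
$$D=\{y:y\le z\text{ for some }z\in R\}\cup\{y:y\prec_\sigma s\text{ and }y\not\ge z\text{ for all }z\in(S\cup S')\setminus R\}.$$
Let $\rho_S$ be the law of a further sample from $\mu_C$ sorted by $4|S|$ independent copies of $D$. If $S\subseteq A\subseteq C$, then the marginal of $\rho_S$ on $A_S$ is the measure $\rho_S$ computed in $A$.

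We check that $\rho_S$ is positive. Let $\tau\in\LE(C_S)$, $s\in S$, and $z\in\{s,s'\}$. Let $I$ be the initial segment of $\tau$ ending at $z$, or the one ending just before $z$. Take $R=I\cap(S\cup S')$, and let $\sigma$ be the restriction of $\tau$ to $(C\setminus\{s\})\cup\{z\}$, with $z$ renamed $s$. Then $D=I$. Sorting $\tau|_C$ by these $4|S|$ segments gives $\tau$.

For $T\subseteq S$, let $j_T\colon\LE(C_S)\to\LE(C^+)$ restrict an order to $C_T$ and then insert $x'$ immediately before $x$ for each $x\in L\setminus T$. Define
$$\mu_C^\epsilon=\sum_{S\subseteq L}\epsilon^{|S|}\sum_{T\subseteq S}(-1)^{|S\setminus T|}(j_T)_*\rho_S.$$
If $s\in S$, the inner sum has zero marginal on $C^+\setminus\{s'\}$, because the terms for $T\setminus\{s\}$ and $T\cup\{s\}$ cancel. So only $S=\emptyset$ contributes to the marginal on $C$, and only sets $S\subseteq A$ contribute to the marginal on $A^+$. This proves (1).

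Given $\tau\in\LE(C^+)$, let $T_0$ be the set of $x\in L$ not immediately preceded by $x'$. Then $\tau$ lies in the range of $j_T$ only if $T\supseteq T_0$. Therefore
$$\mu_C^\epsilon(\tau)=\epsilon^{|T_0|}\rho_{T_0}(\tau|_{C_{T_0}})+O(\epsilon^{|T_0|+1}),$$
which gives (2) and (3).
\end{proof}

\section{A Ramsey theorem}

An \emph{ordered} weighted poset is a weighted poset with a distinguished linear extension, which embeddings must preserve. As usual, $C\to(B)^A_r$ means that for each $r$-coloring of the embeddings $A\to C$, there is an embedding $b\colon B\to C$ such that the color of $b\circ e$ is the same for all embeddings $e\colon A\to B$. A class is \emph{Ramsey} if it contains such a $C$ for all of its members $A,B$ and all $r$.

\begin{theorem}\label{Thm:Ramsey}
The class of ordered weighted posets is Ramsey.
\end{theorem}

We use the partite construction of Ne\v set\v ril and R\"odl \cite{NR89}. The work lies in the partite lemma, where the measure has to be reproduced exactly. Besides the Hales--Jewett theorem, we quote one Ramsey result.

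\begin{fact}\label{Fact:Ramsey}
Let $\mathcal C$ be the class of finite posets with a linear extension, or the class of finite sets with $N\geq 1$ linear orders. Let $\mathcal D$ be a hereditary class of finite structures, in a disjoint finite relational language, which is closed under free amalgamation. Then the class of finite sets carrying both a $\mathcal C$-structure and a $\mathcal D$-structure is Ramsey.
\end{fact}

Indeed, linear orders, posets with a linear extension \cite{NR84,PTW}, and arbitrarily ordered members of $\mathcal D$ \cite{NR77} form Ramsey classes with strong amalgamation, and superpositions of such classes are Ramsey \cite{Bod}. The extra order on the $\mathcal D$-structure is removed by letting it duplicate, on $A$ and $B$, a linear order of the $\mathcal C$-structure.

\begin{defin}
Let $A$ be a weighted poset. An \emph{$A$-system} is a weighted poset $P$ together with a graph on $P$ and a map $\pi\colon P\to A$ such that:
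\begin{enumerate}
\item $\pi$ is \emph{strictly increasing}, i.e.\ $x<y$ implies $\pi(x)<\pi(y)$;
\item the restriction of $\pi$ to each clique is an embedding of weighted posets.
\end{enumerate}
A \emph{transversal} is a clique that $\pi$ maps onto $A$. A \emph{copy} of one $A$-system in another is an embedding of weighted posets which commutes with $\pi$ and preserves edges and non-edges.
\end{defin}

Until the end of Section~\ref{Sec:Words}, fix an $A$-system $P$ whose set $\Sigma$ of transversals is non-empty. Let $\Delta$ be the polytope of measures on $\LE(P)$ which have the same marginal as $\mu_P$ on every clique.

\subsection{Crossovers}

For $S\subseteq P$, let $\mathcal F(S)$ be the space of functions $\LE(P)\to\mathbb Q$ which depend only on the order induced on $S$. The basis in the next lemma is the no-broken-circuit basis of the Varchenko--Gelfand ring of a cone; see \cite{DB}. We include a proof.

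\begin{lemma}\label{Lem:Basis}
There are a basis $\mathcal B$ of $\mathcal F(P)$ and sets $S_b\subseteq P$ for $b\in\mathcal B$ such that, for every $S\subseteq P$, the span of $\{b:S_b\subseteq S\}$ is $\mathcal F(S)$.
\end{lemma}

\begin{proof}
Fix an auxiliary linear order $\lhd$ on $P$. For $y\lhd x$, let $t_{xy}$ be the indicator of $x\prec y$. A \emph{forest} is a set $F$ of such pairs $(x,y)$ with distinct first coordinates, and $t_F$ is the product of the corresponding $t_{xy}$. Monomials in the $t_{xy}$ span $\mathcal F(P)$. For $y\lhd z\lhd x$, we have
$$t_{xy}t_{xz}=t_{xy}(1-t_{zy})+t_{xz}t_{zy}.$$
Applying this repeatedly, starting from the $\lhd$-largest $x$, shows that the $t_F$ span. For an antichain of size $n$ there are $n!$ forests, so in that case the $t_F$ form a basis.

Call $F$ \emph{free} if its variables take all $2^{|F|}$ combinations of values on $\LE(P)$. If $F$ is not free, then some product with a factor $t_{xy}$ or $1-t_{xy}$ for each $(x,y)\in F$ vanishes, and this expresses $t_F$ in terms of proper subforests. So the free forests span. Let $\mathcal B$ consist of their monomials, and for $b=t_F$ let $S_b$ be the set of points occurring in $F$. Freeness depends only on the poset induced on $S_b$. Hence the same argument, applied to $S$, gives the statement about $\mathcal F(S)$.

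It remains to prove independence. Let $F$ be free. As $u\colon P\to\mathbb R$ ranges over the strictly increasing maps, the vectors $(u(x)-u(y))_{(x,y)\in F}$ form a convex set which meets every open orthant, and so contains $0$. Thus some strictly increasing $u$ is constant on each component of the graph $(P,F)$. List the components in a fixed order along which $u$ is non-decreasing. Ordering each component arbitrarily then gives a linear extension of $P$.

For each component $K$, the antichain case provides a signed measure on the orders of $K$ which integrates $t_{F|K}$ to $1$ and all other forest monomials of $K$ to $0$. The product of these is a signed measure on $\LE(P)$. It integrates $t_F$ to $1$, and it integrates $t_{F'}$ to $0$ unless $F'\supseteq F$. This triangularity proves independence.
\end{proof}

Let $x\ne y$ be non-adjacent points of $P$. Suppose $\sigma_{ij}\in\LE(P)$, for $i,j\in\{0,1\}$, are such that the restriction of $\sigma_{ij}$ to $P\setminus\{x\}$ depends only on $i$, and its restriction to $P\setminus\{y\}$ depends only on $j$. Identifying orders with point masses, we call the signed measure
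$$\delta=\sigma_{01}+\sigma_{10}-\sigma_{00}-\sigma_{11}$$
a \emph{crossover}. Note that $-\delta$ is also a crossover. Every clique omits $x$ or $y$, so $\delta$ has zero marginal on each clique.

\begin{lemma}\label{Lem:Span}
The difference of two rational members of $\Delta$ is a combination of crossovers with non-negative rational coefficients.
\end{lemma}

\begin{proof}
By duality, it suffices to show that if $f\in\mathcal F(P)$ is annihilated by all crossovers, then $f\in\sum_K\mathcal F(K)$, where $K$ ranges over the cliques.

Let $x\ne y$ be non-adjacent, named so that $y\not<x$. Let $\alpha,\beta\colon\LE(P)\to\LE(P)$ move $x$ as early as possible and $y$ as late as possible, respectively, without changing the order of the other points. Then $\alpha\sigma$ depends only on $\sigma|_{P\setminus\{x\}}$, and $\beta\sigma$ depends only on $\sigma|_{P\setminus\{y\}}$. Since $y\not<x$, the orders $\alpha\beta\sigma$ and $\alpha\sigma$ agree off $y$. So $\sigma_{00}=\sigma$, $\sigma_{01}=\alpha\sigma$, $\sigma_{10}=\beta\sigma$, $\sigma_{11}=\alpha\beta\sigma$ define a crossover, and
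$$f(\sigma)=f(\alpha\sigma)+\big(f(\beta\sigma)-f(\alpha\beta\sigma)\big).$$
Thus $f\in\mathcal F(P\setminus\{x\})+\mathcal F(P\setminus\{y\})$. By Lemma~\ref{Lem:Basis}, no $b$ in the expansion of $f$ has $\{x,y\}\subseteq S_b$. As this holds for all non-adjacent pairs, each such $S_b$ is a clique.
\end{proof}

\subsection{Words of a given type}\label{Sec:Words}

For $\sigma\in\LE(P)$ and $e\in\Sigma$, we use $\pi$ to view $\sigma|_e$ as a member of $\LE(A)$. Restricting letter by letter, a word $w\in\LE(P)^N$ gives a word $w|_e\in\LE(A)^N$. The \emph{type} of $w$ is the empirical distribution of its letters. Given a coloring of $\LE(A)^N$, we say that $w$ is \emph{monochromatic}, of color $c$, if $w|_e$ has color $c$ for every $e\in\Sigma$.

The second step below is a Cauchy--Schwarz argument of the kind used for product spaces in \cite{HHM}, arranged so that types are controlled exactly.

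\begin{prop}\label{Prop:Words}
Let $\nu\in\Delta$ be positive and rational, and let $r\ge1$. There is $N$ such that every $r$-coloring of $\LE(A)^N$ admits a monochromatic word of type $\nu$.
\end{prop}

\begin{proof}
Suppose not, and fix a bad coloring for each length $N=n!$. For a rational measure $\rho$ on $\LE(P)$ and a color $c$, consider the proportion of words of length $n!$ and type $\rho$ which are monochromatic of color $c$. This is defined for large $n$; let $d_c(\rho)$ be its limit along a fixed non-principal ultrafilter. Call $\rho$ \emph{large} if $d_c(\rho)>0$ for some $c$. We will reach a contradiction by showing that $\nu$ is large. Note that applying a uniformly random permutation to the positions of any word of type $\rho$ gives a uniformly random word of that type.

\medskip
\emph{Step 1: some positive rational $\rho_0\in\Delta$ is large.} Define $\iota\colon\LE(A)\to\LE(P)$ by listing the fibers of $\pi$ in the given order, each fiber being ordered in a fixed way. Then $\iota(\sigma)|_e=\sigma$ for all $e\in\Sigma$, and $\iota_*\mu_A\in\Delta$.

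By the Hales--Jewett theorem, there is $\ell$ such that each $r$-coloring of $\Sigma^\ell$ has a monochromatic combinatorial line. For large $n$, take a word $u$ of type $\nu$ and length $n!/\ell$. To each line $\lambda$ associate a word $w_\lambda$ with $\ell$ blocks: the block is $u$ at a variable coordinate of $\lambda$, and $\iota(u|_e)$ at a coordinate with constant value $e$. The type of $w_\lambda$ is $t\nu+(1-t)\iota_*\mu_A$, where $t>0$ is the proportion of variable coordinates.

Given a permutation of the positions, color $(e_1,\dots,e_\ell)$ by the color of the permuted word $u|_{e_1}\cdots u|_{e_\ell}$. If $\lambda$ is a monochromatic line, then the permuted word $w_\lambda$ is monochromatic. The number of lines and colors does not depend on $n$, so the type of some $w_\lambda$ is large.

\medskip
\emph{Step 2: let $\rho$ be large, $\delta$ a crossover, and $t>0$ rational, and suppose all masses of $\rho$ are at least $4t$. Then $\rho+t\delta$ is large.} Write $\delta$ in terms of orders $\sigma_{ij}$ as above. Fix $m\ge2$, and let $N=n!$ be large. Take a set $Z$ of $4tN$ positions and a map $(\eta_1,\dots,\eta_m)\colon Z\to\{0,1\}^m$ with fibers of equal size. Fill the positions outside $Z$ with letters whose multiplicities are $N(\rho-2t\sigma_{00}-2t\sigma_{11})$. Complete this to a word $v_{ij}$ by writing $\sigma_{\eta_i(z)\eta_j(z)}$ at each $z\in Z$.

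Then $v_{ii}$ has type $\rho$, and $v_{ij}$ has type $\rho+t\delta$ for $i\ne j$. For each $e\in\Sigma$, the word $v_{ij}|_e$ equals $v_{ii}|_e$ or $v_{jj}|_e$. So if $v_{ii}$ and $v_{jj}$ are monochromatic of color $c$, then so is $v_{ij}$.

Apply one random permutation to all of these words, and let $I$ count the $i$ for which $v_{ii}$ becomes monochromatic of color $c$. From $(\mathbb EI)^2\le\mathbb E(I^2)$ we obtain, in the limit,
$$m^2d_c(\rho)^2\le m+m^2d_c(\rho+t\delta).$$
As $m$ is arbitrary, $d_c(\rho+t\delta)\ge d_c(\rho)^2$.

\medskip
To finish, use Lemma~\ref{Lem:Span} to write $\nu-\rho_0=\sum_{j=1}^ka_j\delta_j$ with each $a_j>0$ rational. For a large integer $R$, pass from $\rho_0$ to $\nu$ by adding $(a_1/R)\delta_1,\dots,(a_k/R)\delta_k$ in turn, and doing so $R$ times. The intermediate measures lie within $O(1/R)$ of the segment from $\rho_0$ to $\nu$, on which all masses are bounded away from $0$. So Step 2 applies each time, and $\nu$ is large.
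\end{proof}

\subsection{The partite construction}

A word gives a family of linear orders, but the uniform measure on this family need not be positive. The next lemma will repair that. Let $Q$ be a finite poset and $\pi\colon Q\to A$ a strictly increasing map. Call a measure on $\LE(Q)$ \emph{$\pi$-invariant} if its marginals are preserved by every poset isomorphism between subsets of $Q$ which commutes with $\pi$. For example, given a measure $\lambda$ on $\LE(A)$, list the fibers of $\pi$ in a $\lambda$-random order, and order each fiber uniformly and independently. The resulting measure $\widehat\lambda$ is $\pi$-invariant.

\begin{lemma}\label{Lem:Invariant}
There is a positive rational $\pi$-invariant measure on $\LE(Q)$.
\end{lemma}

\begin{proof}
Fix a strictly increasing $h\colon A\to\N$. For a down-set $D\subseteq Q$, let $s(D)$ be the sum of $(|Q|+1)^{h(\pi(x))}$ over the maximal elements $x$ of $D$. If $D\subsetneq D'$, then $s(D)<s(D')$. Indeed, $D'$ has a new maximal element, and each maximal element of $D$ which is not maximal in $D'$ lies strictly below a new one.

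For rational $\epsilon>0$, define $m$ on down-sets by $\sum_{D'\supseteq D}m(D')=\epsilon^{s(D)}$. By M\"obius inversion, $m(D)=\epsilon^{s(D)}(1+O(\epsilon))$. So for small $\epsilon$, $m$ is a positive probability measure on the down-sets. For $T\subseteq Q$, the probability that an $m$-random down-set contains $T$ depends only on the values of $\pi$ at the maximal elements of $T$. These probabilities, for $T\subseteq S$, determine the law of its trace on $S$. Hence these laws are preserved by isomorphisms commuting with $\pi$.

Now sort a sample from $\widehat{\mu_A}$ by $|Q|$ independent $m$-random down-sets. The law of the result is rational and $\pi$-invariant. It is positive, since the down-sets can be the initial segments of any given linear extension.
\end{proof}

\begin{prop}\label{Prop:Partite}
For every $A$-system $P$ and every $r$,		there is an $A$-system $Q$ such that each $r$-coloring of the transversals of $Q$ is constant on the transversals of some copy of $P$.
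\end{prop}

\begin{proof}
We may assume that $P$ has a transversal. Choose positive rational $\nu_1,\dots,\nu_k\in\Delta$ whose convex hull is a neighborhood of $\mu_P$ in $\Delta$. Going down from $j=k$, apply Proposition~\ref{Prop:Words} to $\nu_j$ to get $N_j$, using as colors the $r$-colorings of $\LE(A)^{N_{j+1}+\dots+N_k}$. Put $N=\sum_jN_j$. Let $\mathcal W$ be the set of words $w_1\cdots w_k$ where $w_j$ has length $N_j$ and type $\nu_j$. Choosing $w_1,\dots,w_k$ in turn, we see that every $r$-coloring of $\LE(A)^N$ admits a monochromatic word in $\mathcal W$.

\medskip
\emph{The underlying set.} For $w\in\mathcal W$, let $P_w$ be the set $P$ with the following structure: the $N$ linear orders listed in $w$; unary predicates recording $\pi$; and binary relations which hold only on edges and record, for each edge, which endpoint comes first in each of the $N$ orders. Let $R$ be the disjoint union of the $P_w$, with the $N$ orders extended arbitrarily.

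Let $\mathcal D$ be the class of finite structures, for the unary and binary relations just described, in which every set of pairwise related points (including every singleton) embeds into $R$. This class is hereditary and closed under free amalgamation. Two transversals of $R$ which carry the same word in $\LE(A)^N$ are isomorphic. Applying Fact~\ref{Fact:Ramsey} once for each such word, we find a member $\widetilde Q$ of $\mathcal D$ with $N$ linear orders, such that for each $r$-coloring of its $|A|$-element subsets, there is a copy of $R$ in which the color of a transversal depends only on its word. By the choice of $\mathcal W$, all transversals of some $P_w$ in this copy then have the same color.

Let $Q$ consist of the points and edges of $\widetilde Q$ which lie in copies of $R$, with $\pi$ given by the unary predicates. On these edges, the binary relations record the $N$ orders correctly. Since $\widetilde Q\in\mathcal D$, each clique of $Q$, together with $\pi$ and the $N$ orders, is therefore isomorphic to a clique of some $P_w$.

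\medskip
\emph{The poset.} Mark $x\in Q$ if $\pi(x)$ is marked. Put $x<y$ if $\pi(x)<\pi(y)$ and $x$ precedes $y$ in all $N$ orders. Then $\pi$ is strictly increasing and the $N$ orders belong to $\LE(Q)$. Each $w\in\mathcal W$ lists every member of $\LE(P)$, so this rule recovers the partial order of $P$ on each copy of $P_w$. It follows that $\pi$ is a poset embedding on each clique of $Q$.

\medskip
\emph{The measure.} Call a measure on $\LE(Q)$ \emph{correct} if, for every clique $K$, the map $\pi$ carries its marginal on $K$ to the marginal of $\mu_A$ on $\pi[K]$. For $1\le j\le k$, let $\theta_j$ be the average of the $N_j$ orders in the $j$-th block. Then $\theta_j$ is correct, and its marginal on each copy of each $P_w$ is $\nu_j$.

Let $\theta$ be given by Lemma~\ref{Lem:Invariant}, and let $\lambda$ be its marginal on some transversal, viewed on $\LE(A)$. For a small rational $s>0$, we have $\mu_A=s\lambda+(1-s)\lambda'$ for some measure $\lambda'$. Then $\theta_0=s\theta+(1-s)\widehat{\lambda'}$ is positive and $\pi$-invariant. It is correct, because each clique is isomorphic over $A$, as a poset, to a subset of that transversal. By $\pi$-invariance, $\theta_0$ has one and the same marginal $\nu_0$ on all copies of all the $P_w$. By correctness, $\nu_0\in\Delta$.

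By the choice of $\nu_1,\dots,\nu_k$, there is a rational convex combination $\mu_P=\sum_{j=0}^kt_j\nu_j$ with $t_0>0$. Set $\mu_Q=\sum_{j=0}^kt_j\theta_j$. This measure is positive, rational and correct, so $Q$ is an $A$-system. Each $P_w$ inside a copy of $R$ is now a copy of $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Ramsey}]
Fix ordered weighted posets $A\subseteq B$ and $r$. For each isomorphism type of non-empty substructure of $B$, introduce a relation holding of the increasing enumerations of the substructures of that type. By Fact~\ref{Fact:Ramsey}, there is a poset $C$, with a linear extension and with relations of this kind, such that $C\to(B)^A_r$. Call a subset of $C$ \emph{covered} if it lies in a copy of $B$. Because of the added relations, each covered set inherits the structure of a weighted poset, independently of the copy. Let $a_1,\dots,a_n$ list the embeddings $A\to C$ with covered image.

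A \emph{picture} is a weighted poset $P$ with a graph and a strictly increasing $\pi\colon P\to C$ which maps each clique isomorphically onto a covered set. Let $P_0$ be the free amalgam over $\emptyset$ of copies of $B$, one projecting along each embedding $B\to C$, with each copy made a clique.

Given $P_{i-1}$, the set $P'=\pi^{-1}(a_i[A])$ with the induced graph is an $A$-system. Let $Q$ be given by Proposition~\ref{Prop:Partite} for $P'$. Form $P_i$ from $Q$ by freely amalgamating a fresh copy of $P_{i-1}$ over each copy of $P'$ in turn, taking the union of the graphs and of the projections. The projection is still strictly increasing. A clique is either a clique of $Q$ or a clique of one of the attached copies. So $P_i$ is a picture.

Order $P_n$ by listing the fibers of $\pi$ according to the linear order of $C$. Each clique projecting onto $a_i[A]$ then defines an embedding of the ordered weighted poset $A$. Given an $r$-coloring of the embeddings $A\to P_n$, apply Proposition~\ref{Prop:Partite} for $i=n,\dots,1$. This gives a copy of $P_0$ in which the color of such a clique depends only on $i$. We obtain a coloring of the $a_i$, and $C\to(B)^A_r$ gives an embedding $B\to C$ which is monochromatic for it. The corresponding copy of $B$ in our copy of $P_0$ is as required.
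\end{proof}

\section{The group}\label{Sec:Group}

We build an increasing sequence of weighted posets $C_n$ with union $M$. Start with an antichain $C_0$ consisting of one marked and one unmarked point. Given $C_n$, use Proposition~\ref{Prop:Split} to make $C_n^+$ a weighted poset, with $\epsilon$ so small that every $x'$ immediately precedes $x$ with probability at least $1-2^{-n}$. Then use Theorem~\ref{Thm:Ramsey} and finitely many free amalgamations to obtain $C_{n+1}\supseteq C_n^+$ satisfying the following.
\begin{enumerate}
\item[(a)] Each isomorphism $f$ between substructures of $C_n^+$ extends to an embedding $\bar f\colon C_n^+\to C_{n+1}$ such that $C_n^+\cup\bar f[C_n^+]$ is, as a poset, the free amalgam over the range of $f$.
\item[(b)] For each $A\subseteq C_n^+$ and $\sigma\in\LE(C_n^+)$, there is $\tau\in\LE(C_{n+1})$ such that
$$(C_{n+1},\tau)\to(C_n^+,\sigma)^{(A,\sigma|_A)}_{n+1}.$$
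\end{enumerate}
There are only countably many weighted posets, so by bookkeeping we can also arrange:
\begin{enumerate}
\item[(c)] If $A\subseteq M$ is finite and $B\supseteq A$ is a weighted poset, then $B$ embeds into $M$ over $A$.
\end{enumerate}

For marked $x\in C_k$, write $x_k$ for the point $x'$ of $C_k^+$. So if $x\in C_n$ is marked, then $x_n<x_{n+1}<\dots<x$. For $m\ge n$, put
$$E_{n,m}=C_n\cup\{x_k:x\in C_n\text{ marked},\ n\le k\le m\}\subseteq C_m^+,\qquad E_n=\bigcup_{m\geq n}E_{n,m}.$$

\begin{defin}
From now on, $G$ is the group of permutations $g$ of $M$ which restrict to embeddings of weighted posets on all finite sets, and which satisfy, for each marked $x$,
$$g(x_k)=(gx)_k\quad\text{for all sufficiently large }k.$$
We write $V_n$ for the pointwise stabilizer of $E_n$ in $G$.
\end{defin}

Let $T$ be the countable set of sequences $t\in M^{\N}$ for which there is a marked $x$, necessarily unique, with $t(k)=x_k$ for all large $k$. Then $G$ is the automorphism group of the two-sorted structure $(M,T)$, where we add the maps $t\mapsto t(k)$ and $t\mapsto x$. In this way $G$ is a closed subgroup of $S_\infty$, and the $V_n$ form a base of open subgroups at the identity.

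Let $X=\LE(M)$. This is a metrizable $G$-flow, with $y\prec_{\xi g}z$ iff $gy\prec_\xi gz$. The measures $\mu_{C_n}$ determine an invariant measure $\mu$ on $X$ with full support.

\begin{lemma}\label{Lem:Extend}
Each isomorphism $f$ between substructures of $C_m$ extends to some $g\in G$ with $g(x_k)=(fx)_k$ for all marked $x\in\mathrm{dom}(f)$ and all $k\ge m$.
\end{lemma}

\begin{proof}
By Proposition~\ref{Prop:Split}(1), setting $x_m\mapsto(fx)_m$ extends $f$ to an isomorphism between substructures of $C_m^+$. By (a), we can extend further to an isomorphism between substructures of $C_{m+1}$ whose domain, or whose range, is $C_m^+$. Repeat, alternating between domain and range, and take the union.
\end{proof}

An invariant measure on $X$ can be viewed as a rule which turns a distribution of rankings into a random ranking, consistently under restriction and respecting unanimity. The next proposition says that the only such rule is random dictatorship. Its first step is a version of the additivity theorem of McLennan \cite{McL}, which builds on \cite{BS}.

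\begin{prop}\label{Prop:UE}
The only invariant measure on $X$ is $\mu$.
\end{prop}

\begin{proof}
Let $\nu$ be invariant. By Lemma~\ref{Lem:Extend} and (c), there is a function $\phi$ on $\mathbb Q\cap(0,1)$ with $\nu(a\prec b)=\phi(\mu(a\prec b))$ for all incomparable unmarked $a,b\in M$. We first show that $\phi(q)=q$. We will use that a rational point in the interior of a rational polytope is a positive rational convex combination of any finite list of rational points whose hull is the polytope.

For $n\ge2$, consider the poset on $\{a_i,b_i:1\le i\le n\}$ whose only relations are $a_i<b_j$ for $i\ne j$. The events $b_i\prec a_i$ are pairwise disjoint, each can occur, and it can happen that none does. So for rational $0<q<1/n$, this poset has a weighting in which each of these events has probability $q$. Embedding it into $M$, with no point marked, gives $\phi(q)\le1/n$.

On an antichain $\{a,b,c\}$, the possible triples $(p,p',q)$ of probabilities of $a\prec b$, $b\prec c$, $a\prec c$ form the polytope $\{0\le p+p'-q\le1\}\subseteq[0,1]^3$. The third event implies one of the first two. Hence $\phi(q)\le\phi(p)+\phi(p')$ whenever $q<p+p'<1$. By induction on $k\le n$, if $q<k/n$, then $\phi(q)\le k/n$. So $\phi(q)\le q$. Since $\phi(q)+\phi(1-q)=1$, equality holds.

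Now let $A\subseteq M$ be finite with $|\LE(A)|\ge2$. For each triple $i=(\sigma,y,z)$, where $\sigma\in\LE(A)$ and $y$ immediately precedes $z$ in $\sigma$, add new unmarked points $a_i,b_i$; we say that $i$ \emph{belongs to} $\sigma$. Call the resulting set $B$. Extend each $\sigma\in\LE(A)$ to a linear order $\tilde\sigma$ of $B$ as follows. If $i=(\sigma,y,z)$, insert the new points as $y\prec b_i\prec a_i\prec z$. Put all other points $a_j$ at the beginning, and all other points $b_j$ at the end.

Order $B$ by the intersection of the $\tilde\sigma$. This induces the given order on $A$, and
$$y<b_i\ \text{ and }\ a_i<z\quad\text{if }i=(\sigma,y,z),\qquad a_i<b_j\quad\text{if $i$ and $j$ belong to different orders.}$$
Fix a rational $\epsilon\in(0,1)$. Weight $B$ by sampling $\sigma$ from $\mu_A$, and then taking $\tilde\sigma$ with probability $1-\epsilon$ and a uniform extension of $\sigma$ in $\LE(B)$ otherwise. By (c), we may assume $B\subseteq M$.

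Let $F_i$ be the event $b_i\prec a_i$. If $i$ belongs to $\sigma$, then $\nu(F_i)=\mu(F_i)\ge(1-\epsilon)\mu_A(\sigma)$. Let $F_\sigma$ be the union of the $F_i$ with $i$ belonging to $\sigma$. The events $F_\sigma$ are pairwise disjoint, so $\nu(F_\sigma)\le\epsilon+(1-\epsilon)\mu_A(\sigma)$. Hence $\nu(F_\sigma\setminus F_i)\le\epsilon$ for each such $i$. When all of these $F_i$ occur, the order induced on $A$ is $\sigma$. Therefore
$$\nu(\{\xi:\xi|_A=\sigma\})\ge(1-\epsilon)\mu_A(\sigma)-|A|\epsilon.$$
As $\epsilon$ and $\sigma$ are arbitrary, the marginal of $\nu$ on $A$ is $\mu_A$.
\end{proof}

\section{The universal minimal flow}

We keep the notation of Section~\ref{Sec:Group}. Let $Y=S_G(X)$, with its metric $\partial$, and from now on write $\pi\colon Y\to X$ for the highly proximal map $\pi_X$. We will show that $Y\cong M(G)$ and deduce the main theorem.

\begin{theorem}\label{Thm:Main}
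There is a closed subgroup $G$ of $S_\infty$ which is uniquely ergodic and for which $M(G)$ is not metrizable.
\end{theorem}

We begin by finding compatibility points. For $m\ge n$, let $O_{n,m}$ be the clopen set of $\xi\in X$ such that $x_m$ immediately precedes $x$ in $\xi|_{E_{n,m}}$ for every marked $x\in C_n$. For such $\xi$, the positions of the later points $x_k$ are forced. Thus
\begin{equation}\label{Eq:Forced}
\text{if $\xi\in O_{n,m}$ and $\xi'\in X$ agrees with $\xi$ on $E_{n,m}$, then $\xi'$ agrees with $\xi$ on $E_n$.}
\end{equation}
We also have $O_{n,m}\subseteq O_{n,m+1}$, and $O_{n',m}\subseteq O_{n,m}$ for $n\le n'\le m$. By construction, $\mu(O_{n,m})\ge1-2^{-m}$. So
$$X_0=\bigcap_n\bigcup_{m\ge n}O_{n,m}$$
is a $G_\delta$ set of measure one, and hence dense. By \eqref{Eq:Forced}, for $\xi\in X_0$ the $V_n$-invariant set $N_n(\xi)=\{\xi':\xi'|_{E_n}=\xi|_{E_n}\}$ is clopen.

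\begin{lemma}\label{Lem:Transitive}
The action of $G$ on $X$ is topologically transitive. For $\xi\in X_0$, so are the actions of $V_n$ on $N_n(\xi)$ and on $\pi^{-1}(N_n(\xi))$.
\end{lemma}

\begin{proof}
Two non-empty open subsets of $N_n(\xi)$ contain the cylinders over some $\sigma,\tau\in\LE(C_m^+)$, where $m\ge n$. These two orders agree on $E_{n,m}$. Apply (a) to the identity map $f$ of $E_{n,m}$, and extend $\bar f$ to $g\in G$ by Lemma~\ref{Lem:Extend}, applied in $C_{m+1}$. Then $g\in V_n$. Since the amalgam in (a) is free, some $\xi'\in X$ extends $\sigma$ and has $\xi'g$ extending $\tau$. This proves the claim for $N_n(\xi)$. The same argument with $f$ empty works for $X$. The claim for $\pi^{-1}(N_n(\xi))$ follows by applying $\pi_{fib}$ to the given open sets.
\end{proof}

\begin{prop}\label{Prop:Compatible}
For each $\xi\in X_0$, the fiber $\pi^{-1}(\xi)$ consists of a single compatibility point. The flow $Y$ has a comeager orbit and exactly one invariant measure.
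\end{prop}

\begin{proof}
Given $c>0$, choose $n$ with $V_n\subseteq U_c$. By Lemma~\ref{Lem:Transitive} and \eqref{Eq:Topometric}, the open set $\pi^{-1}(N_n(\xi))$ has $\partial$-diameter at most $c$. This proves the first statement.

As $X$ is metrizable and topologically transitive, comeagerly many of its points have dense orbit, so some $\xi\in X_0$ does. Fact~\ref{Fact:Z}(3) then gives a comeager orbit in $Y$.

For $f\in C(Y,\mathbb R)$, the maximum and minimum of $f$ on $\pi^{-1}(\xi)$ are semi-continuous functions of $\xi$ which agree on $X_0$. So exactly one measure on $Y$ projects to $\mu$. By its uniqueness, it is invariant. By Proposition~\ref{Prop:UE}, there is no other invariant measure.
\end{proof}

The set $\pi^{-1}(X_0)$ is a dense $G_\delta$ in $Y$. So we may fix $p$ in the comeager orbit with $\xi=\pi(p)\in X_0$. Let $H$ be the stabilizer of $p$, which is also the stabilizer of $\xi$. By Fact~\ref{Fact:Z}(3), $Y\cong\Sa(H\backslash G)$.

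\begin{lemma}\label{Lem:Homogeneous}
If $g\in G$ and $\xi g\in N_n(\xi)$, then $g$ agrees on $E_n$ with a member of $H$.
\end{lemma}

\begin{proof}
By the Effros theorem, $pV_n$ and $pgV_n$ are relatively open in the dense orbit $pG$. Both lie in $\pi^{-1}(N_n(\xi))$ and are $V_n$-invariant, so they intersect by Lemma~\ref{Lem:Transitive}. Hence $g\in HV_n$.
\end{proof}

\begin{prop}\label{Prop:EA}
$H$ is extremely amenable.
\end{prop}

\begin{proof}
By the criterion of Kechris, Pestov, and Todor\v cevi\'c \cite[Section 4]{KPT}, applied to the open subgroups $H\cap V_n$, it suffices to prove the following. For each $n$, each $r$-coloring $\chi$ of $\{h|_{E_n}:h\in H\}$, and each finite $F\subseteq H$, there is $h\in H$ such that $\chi(hf|_{E_n})$ is the same for all $f\in F$.

Choose $\ell\ge n$ with $f(x_k)=(fx)_k$ for all $f\in F$, all marked $x\in C_n$, and all $k\ge\ell$. Choose $n'\ge\ell$ with $f[E_{n,\ell}]\subseteq C_{n'}$ for all $f\in F$. Then $f[E_{n,m}]\subseteq E_{n',m}$ for every $m\ge n'$. Fix $m\ge\max(n',r)$ with $\xi\in O_{n',m}$. Order $A=E_{n,m}$ and $B=C_m^+$ by $\xi$, and let $\tau\in\LE(C_{m+1})$ be given by (b). Since $\xi$ has dense orbit, there is $g\in G$ such that $\xi g$ extends $\tau$.

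For an ordered embedding $e\colon A\to(C_{m+1},\tau)$, let $\tilde e\in G$ be given by Lemma~\ref{Lem:Extend}, applied in $C_{m+1}$. Note that $e$ determines $\tilde e|_{E_n}$. The order $\xi g\tilde e$ agrees with $\xi$ on $A$, and hence on $E_n$ by \eqref{Eq:Forced}. By Lemma~\ref{Lem:Homogeneous}, we may therefore give $e$ the color $\chi(g\tilde e|_{E_n})$.

Let $b\colon B\to(C_{m+1},\tau)$ be monochromatic, and extend it to $\tilde b\in G$ in the same way. The order $\xi g\tilde b$ agrees with $\xi$ on $E_{n',m}\subseteq B$. So by \eqref{Eq:Forced} and Lemma~\ref{Lem:Homogeneous}, $g\tilde b$ agrees on $E_{n'}$ with some $h\in H$. For $f\in F$, the map $f|_A$ is an ordered embedding of $A$ into $B$. With $e=b\circ f|_A$, we have
$$hf|_{E_n}=g\tilde bf|_{E_n}=g\tilde e|_{E_n}.$$
So all of these maps have the same color.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
By Proposition~\ref{Prop:EA}, $H$ fixes a point of $M(G)$, so there is a $G$-map $Y\cong\Sa(H\backslash G)\to M(G)$. Since $Y$ has an invariant measure, $G$ is amenable. Every subflow of $X$ then carries an invariant measure, which by Proposition~\ref{Prop:UE} is the fully supported measure $\mu$. So $X$ is minimal, and hence so is $Y$. By Fact~\ref{Fact:Z}(4), $Y\cong M(G)$. By Proposition~\ref{Prop:Compatible}, $G$ is uniquely ergodic.

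Write $C_0=\{x,y\}$ with $x$ marked, so that $y$ is incomparable with every $x_k$. The sets
$$W_k=\pi^{-1}\big(\{\zeta\in X:x_k\prec_\zeta y\prec_\zeta x_{k+1}\}\big),\qquad k\in\N,$$
are non-empty, clopen, pairwise disjoint, and $V_0$-invariant. Choose $c>0$ with $U_{2c}\subseteq V_0$. By \eqref{Eq:Topometric}, points of different sets $W_k$ are at $\partial$-distance greater than $c$. Thus $(Y,\partial)$ is not compact, and by Fact~\ref{Fact:Z}(2), $M(G)$ is not metrizable.
\end{proof}

Our group has infinitely many orbits on pairs, since the weights take infinitely many values. For oligomorphic groups, amenability alone does not make $M(G)$ metrizable: this follows from the recent theorem of Brenner, Hubi\v cka, Jahel, and Ne\v set\v ril \cite{BHJN} that symplectic spaces over $\mathbb F_2$ have infinite Ramsey degrees.

\begin{que}
Is there a uniquely ergodic, closed oligomorphic subgroup of $S_\infty$ whose universal minimal flow is not metrizable?
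\end{que}

By Corollary~\ref{Cor:GPP}, the universal minimal flow of such a group would have a comeager orbit.

\end{document}
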